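\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Lm}[subsubsection]{Lemma}
\newtheorem{Pp}[subsubsection]{Proposition}
\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Cor}[subsubsection]{Corollary}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Rem}[subsubsection]{Remark}
\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\sssec}{\subsubsection}
\nc{\on}{\operatorname}
\nc{\ov}{\overline}
\nc{\cA}{\mathcal A}\nc{\cE}{\mathcal E}\nc{\cF}{\mathcal F}
\nc{\cG}{\mathcal G}\nc{\cH}{\mathcal H}\nc{\cL}{\mathcal L}
\nc{\cM}{\mathcal M}\nc{\cN}{\mathcal N}\nc{\cO}{\mathcal O}
\nc{\cR}{\mathcal R}\nc{\cS}{\mathcal S}\nc{\cV}{\mathcal V}
\nc{\cY}{\mathcal Y}
\renewcommand{\gg}{\mathfrak g}
\nc{\ga}{\mathfrak a}\nc{\gh}{\mathfrak h}\nc{\gl}{\mathfrak l}
\nc{\gm}{\mathfrak m}\nc{\gn}{\mathfrak n}\nc{\gp}{\mathfrak p}
\nc{\gs}{\mathfrak s}\nc{\gu}{\mathfrak u}\nc{\gz}{\mathfrak z}
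\nc{\A}{\mathbb A}\nc{\OO}{\mathbb O}\nc{\QQ}{\mathbb Q}
\nc{\Ga}{\mathbb G_a}
\nc{\Bun}{\on{Bun}}\nc{\Eis}{\on{Eis}}\nc{\Ind}{\on{Ind}}
\nc{\WO}{\on{WO}}\nc{\WOb}{\ov{\on{WO}}}\nc{\Ad}{\on{Ad}}
\nc{\Lie}{\on{Lie}}\nc{\GL}{\on{GL}}\nc{\pr}{\on{pr}}
\nc{\Fil}{\on{Fil}}\nc{\IC}{\on{IC}}
\nc{\ev}{\mathit{ev}}\nc{\eps}{\epsilon}
\nc{\QED}{$\square$}

\begin{document}
\title{Unipotent periods, nilpotent orbits and Eisenstein series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the nilpotent elements for which an automorphic form has a nonzero Fourier coefficient control its periods over all unipotent subgroups, and that they behave as a singular support under restriction, multiplication and induction. We determine the largest Fourier coefficients of Eisenstein series on any reductive group, as conjectured by Ginzburg. We also prove Lysenko's conjecture that his filtration on $Shv(\Bun_G)$ is compatible with the parabolic induction.
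\end{abstract}
\maketitle

\section{Introduction}

\sssec{} Let $G$ be a reductive group over a global field $F$. A nilpotent element $f\in\gg$ gives rise to a Fourier coefficient of automorphic forms on $G$ (\cite{GRS1}, \cite{Ginz}), the global analog of the degenerate Whittaker models of \cite{MW1}. For a set $\pi$ of automorphic forms write $\WO(\pi)$ for the set of those $f$ whose coefficient does not vanish on $\pi$. Lysenko \cite{Ly} defined these coefficients for sheaves on $\Bun_G$ and used them to filter $Shv(\Bun_G)$. He conjectured that they detect the nilpotent orbits which appear in the singular support, when the latter is nilpotent.

An automorphic form has no singular support. One may still ask whether $\WO(\pi)$ obeys the rules that a singular support would obey. First, does it control the integral of $\pi$ against a character $\chi$ of an arbitrary unipotent subgroup $N$? Such integrals arise whenever a global integral is unfolded, and they are usually treated one at a time by exchanging roots \cite{GRS2}. Second, do Eisenstein series correspond to the induction of nilpotent orbits? This was conjectured for functions in (\cite{Ginz}, Section~5), and the upper bound for sheaves is (\cite{Ly}, Conjecture~2.3.6).

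\sssec{} We answer both questions for all $G$. The integral attached to $(N,\chi)$ vanishes on $\pi$ unless the affine space $d\chi+\gn^{\perp}$ meets $\WO(\pi)$. It is nonzero if a smallest nilpotent element of this affine space is a largest element of $\WO(\pi)$ (Theorem~\ref{Th_periods}). This gives the expected estimates for restrictions, products and Poincar\'e series. For the discrete spectrum of $\GL_n$ it decides the vanishing of every unipotent period. The conjectures of Ginzburg and of Lysenko are Theorems~\ref{Th_Eis} and~\ref{Th_sheaves}. The latter also covers the compactified Eisenstein series of (\cite{Ly}, Question~2.3.8).

\sssec{} The closest earlier works are \cite{GGS1}, \cite{GGS2} and \cite{GGKPS}. They treat, in characteristic zero, the periods attached to a grading of $\gg$ and an element of degree $-2$. We borrow from them the idea of deforming the grading along a line, and the reduction to elements which are distinguished in a Levi subgroup. What we add is to deform Kirillov's representations \cite{Ki} of the whole unipotent radical of a parabolic, in place of characters of a subgroup of it. This is what reaches arbitrary $(N,\chi)$. Further classes of unipotent periods on $\GL_n$ are studied in \cite{Ts}, and estimates of the same shape for annihilator varieties are proved in \cite{GS}.

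For $\GL_n$ the conjecture of Ginzburg was proved for degenerate Eisenstein series in \cite{Cai1}, see also \cite{Ts}. Special cases for classical groups appear in \cite{Cai2}, and the $p$-adic analog is in \cite{MW1}.

\ssec{Conventions}

\sssec{} Let $F$ be a field of characteristic $p\ge 0$ and $G$ a connected reductive group over $F$. If $p>0$, we assume that $G$ is a Levi subgroup of a reductive group for which $p$ is very good. We view $\gg=\Lie G$ as a vector space over $F$ and identify it with $\gg^*$ by an invariant nondegenerate symmetric form $B$. Subgroups and cocharacters are defined over $F$, and conjugation is by $G(F)$.

A nilpotent orbit is an orbit over $\bar F$. For nilpotent $f,f'$ we write $f\le f'$ if $f$ lies in the closure of the orbit of $f'$, and $f<f'$ if moreover the two orbits differ. The words maximal and minimal refer to this order. A nilpotent $f$ is \emph{distinguished} in $G$ if every $F$-split torus centralizing $f$ is central in $G$.

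We call $p$ \emph{large} if $p=0$ or $p$ exceeds the Coxeter numbers of the simple factors of $G_{\bar F}$. In this case the unipotent radical of any parabolic is canonically identified with its Lie algebra by an exponential map satisfying the Campbell--Hausdorff formula (\cite{Se}, Section~5).

\sssec{} A rational cocharacter $S$ of $G$ defines a $\QQ$-grading of $\gg$. We use the notations $\gg_{S=r}$, $\gg_{S>r}$ and so on, and $\gg_{S=r,\,Z<0}$ for commuting $S,Z$. Let $P_S$ be the parabolic with Lie algebra $\gg_{S\ge 0}$. For $r>0$ it has split unipotent normal subgroups $U_{S>r}\subset U_{S\ge r}\subset U_{S>0}$ with the corresponding Lie algebras. By the Chevalley relations there are $P_S$-equivariant isomorphisms
$$
U_{S\ge r}/U_{S>r}\simeq \gg_{S\ge r}/\gg_{S>r},\qquad U_{S>1}/U_{S>2}\simeq\gg_{S>1}/\gg_{S>2}.
$$
Any $y\in\gg_{S=r}$ lifts to some $u\in U_{S\ge r}(F)$. If $x\in\gg_{S\ge -2}$ has the component $x_{-2}$ in degree $-2$, then
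\begin{equation}
\label{eq_Ad}
\Ad_u x\equiv x+[y,x_{-2}]\mod \gg_{S>r-2}.
\end{equation}

\sssec{}
\label{Sect_adapted}
A cocharacter $h$ is \emph{adapted} to a nilpotent $f$ if $-h$ is associated to $f$ in the sense of (\cite{Ja}, Section~5). For $p=0$ this means that $h$ and $f$ belong to an $\mathfrak{sl}_2$-triple $(e,h,f)$. We use the following facts from \emph{loc.cit.} and \cite{McN}.
\begin{itemize}
\item Every maximal split torus of the stabilizer of the subspace $Ff$ contains an adapted cocharacter. Any two adapted cocharacters are conjugate under $Z_G(f)(F)$.
\item One has $f\in\gg_{h=-2}$ and $\gg_{h<0}\subset[f,\gg]$, and $[f,\gg]$ is the tangent space to the orbit of $f$.
\item If $f$ and $h$ lie in a Levi subgroup $L$, then $h$ is adapted to $f$ in $L$ iff it is adapted to $f$ in $G$.
\end{itemize}

\section{Main results}

\ssec{Unipotent periods}

\sssec{} A \emph{datum} is a split unipotent subgroup $N\subset G$ together with a homomorphism $\chi:N\to\Ga$. Call it \emph{linear} if $p$ is large, $N=\exp\gn$ for a subalgebra $\gn$ of the nilradical of a parabolic, and $\chi\circ\exp$ is linear. For $p=0$ every datum is linear. For a linear datum set
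$$
\Lambda(N,\chi)=\{x\in\gg\mid B(x,y)=d\chi(y)\ \text{for all}\ y\in\gn\}.
$$

\begin{Def} A spectrum is a set $\cS$ of data with the following properties.
\begin{itemize}
\item[(S1)] $\cS$ is stable under conjugation.
\item[(S2)] Let $(N',\chi')$ be a datum and $1\to N\to N'\to V\to 1$ an exact sequence, where $N$ is split unipotent and $V$ is a vector space. Then $(N,\chi'|_N)\in\cS$ iff $(N',\chi'+\lambda)\in\cS$ for some $\lambda\in V^*$.
\end{itemize}
\end{Def}

\sssec{}
\label{Sect_sources}
Spectra arise in the following ways.

\smallskip\noindent
1) Let $F$ be global, $\A$ its ring of ad\`eles and $\psi$ a nontrivial character of $\A/F$. Write $[H]=H(F)\backslash H(\A)$. For any set $\pi$ of continuous functions on $[G]$ let $\cS(\pi)$ be the set of data such that the period
$$
\int_{[N]}\varphi(ng)\,\psi(-\chi(n))\,dn
$$
is nonzero for some $\varphi\in\pi$ and $g\in G(\A)$. The property (S2) is the Fourier expansion on the compact group $[V]$.

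\smallskip\noindent
2) Let $F$ be finite or local non-archimedean, $\psi$ a nontrivial character of $F$, and $\pi$ a smooth complex representation of $G(F)$. Take the data for which the coinvariants $\pi_{N(F),\psi\circ\chi}$ are nonzero. The property (S2) holds, because a nonzero smooth representation of $V(F)$ has nonzero coinvariants for some character.

\smallskip\noindent
3) Let $X$ be a smooth proper connected curve and $G$ a reductive group over an algebraically closed field $k$. Work with ind-constructible $\ell$-adic sheaves as in \cite{Ly}. Pick an algebraically closed extension $k'/k$ of infinite transcendence degree, and set $F=k'(X)$. In Section~\ref{Sect_sheaf_periods} we attach a spectrum $\cS(K)$ to any $K\in Shv(\Bun_G)$.

\sssec{} Let $f\in\gg$ be nilpotent and $h$ adapted to $f$. Set $N_f=U_{h\ge 2}$, and let $\chi_f$ be the composition of $N_f\to\gg_{h=2}$ with $B(f,\cdot)$. For a spectrum $\cS$ put
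$$
\WO(\cS)=\{f\in\gg\ \text{nilpotent}\mid (N_f,\chi_f)\in\cS\}.
$$
Let $\WOb(\cS)\subset\gg\otimes\bar F$ be the union of the closures of the orbits meeting $\WO(\cS)$. We write $\WO(\pi)$ for $\WO(\cS(\pi))$, and similarly for $K$.

More generally, let $Q=LU_Q$ be a parabolic with a Levi decomposition and $f\in\gl$ nilpotent. Let $\delta(Q,f)$ be the pull-back to $Q$ of the datum $(N_f,\chi_f)$ of $L$. Its period is a Fourier coefficient of the constant term along $Q$.

\begin{Thm}
\label{Th_periods}
Assume $p$ large. Let $(N,\chi)$ be a linear datum and $\Lambda=\Lambda(N,\chi)$.

\smallskip\noindent
i) There is a set $\cE$ of data $\delta(Q,f)$, each with $f\in\Lambda$ and $f$ distinguished in $L$, such that for every spectrum $\cS$ one has $(N,\chi)\in\cS$ iff $\cE\cap\cS\ne\emptyset$.

\smallskip\noindent
ii) If $(N,\chi)\in\cS$ then $\Lambda\cap\WO(\cS)\ne\emptyset$.

\smallskip\noindent
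iii) If some maximal element of $\WO(\cS)$ lies in $\Lambda$ and is minimal among the nilpotent elements of $\Lambda$, then $(N,\chi)\in\cS$.
\end{Thm}

No torus is assumed to normalize $N$. Note also that the intersection in ii) consists of $F$-rational elements.

\begin{Cor}
\label{Cor_rules}
Let $F$ be a number field, and $\pi,\pi'$ sets of continuous functions on $[G]$.

\smallskip\noindent
i) Let $H\subset G$ be a connected reductive subgroup and $\pr:\gg^*\to\gh^*$ the projection. Then $\WOb(\pi|_{[H]})$ lies in the closure of $\pr(\WOb(\pi))$.

\smallskip\noindent
ii) The set $\WOb(\pi\cdot\pi')$ lies in the closure of $\WOb(\pi)+\WOb(\pi')$.

\smallskip\noindent
iii) Let $H\subset G$ be any algebraic subgroup, $\rho:H\to M$ a homomorphism to a connected reductive group, and $\tau$ a set of continuous functions on $[M]$. Let $\phi$ be a continuous function on $G(\A)$ all of whose right translates restrict on $H(\A)$ to elements of $\rho^*\tau$. Assume that $\Phi(g)=\sum_{\gamma\in H(F)\backslash G(F)}\phi(\gamma g)$ converges absolutely and locally uniformly. Then $\WOb(\Phi)$ lies in the closure of
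$$
G\cdot\{x\in\gg^*\otimes\bar F\mid x|_{\gh}\in\rho^*\WOb(\tau)\}.
$$
\end{Cor}

\ssec{Compatibility with the parabolic induction}

\sssec{} In this subsection $p$ need not be large. Let $P=MU$ be a parabolic and $\OO$ a nilpotent orbit of $M$. By \cite{LS}, $G\cdot(\ov{\OO}+\gu)$ is the closure of a single orbit $\Ind_{\gm}^{\gg}(\OO)$, of dimension $\dim\OO+2\dim\gu$.

\sssec{} Let $F$ be global, and fix a maximal compact subgroup $\mathbf K\subset G(\A)$ as in \cite{MW3}. Let $\tau$ be a finitely generated subrepresentation of the space of automorphic forms on $[M]$. Let $I(\tau)$ be the space of $\mathbf K$-finite functions $\phi$ on $U(\A)M(F)\backslash G(\A)$ such that $m\mapsto\phi(m\kappa)$ lies in $\tau$ for all $\kappa\in\mathbf K$. In the notations of \emph{loc.cit.} set
$$
\phi_s=\phi\, e^{\langle s+\rho_P,H_P\rangle},\qquad E(\phi,s)(g)=\sum_{\gamma\in P(F)\backslash G(F)}\phi_s(\gamma g).
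$$
For $\on{Re}(s)$ sufficiently dominant all these series converge absolutely and locally uniformly. For such $s$ let $\Eis_s(\tau)=\{E(\phi,s)\mid\phi\in I(\tau)\}$.

\begin{Thm}
\label{Th_Eis}
Let $s$ be in this domain of convergence.

\smallskip\noindent
i) Every element of $\WO(\Eis_s(\tau))$ is conjugate to an element of $\WO(\tau)+\gu$.

\smallskip\noindent
ii) Let $y$ be a maximal element of $\WO(\tau)$ and $\OO$ its orbit. Then every $f\in y+\gu$ lying in $\Ind_{\gm}^{\gg}(\OO)$ belongs to $\WO(\Eis_s(\tau))$, and such $f$ exist.

\smallskip\noindent
So, $\WOb(\Eis_s(\tau))$ is the union of the closures of the orbits $\Ind_{\gm}^{\gg}(\OO)$, where $\OO$ runs through the maximal orbits in $\WOb(\tau)$.
\end{Thm}

\begin{Rem} By meromorphic continuation \cite{BL}, i) holds for all the Laurent coefficients of $E(\phi,s)$, and for given $f$ the assertion ii) holds outside a proper analytic subset of values of $s$. We do not determine which orbits survive at the special values of $s$, in particular in the residual spectrum.
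\end{Rem}

\sssec{} Now take the setting 3) of Section~\ref{Sect_sources}. For a closed invariant subset $Y$ of the nilpotent cone write $\Fil_Y(G)\subset Shv(\Bun_G)$ for the subcategory denoted $F_Y$ in (\cite{Ly}, Definition~2.1.10). By Lemma~\ref{Lm_compare}, it consists of those $K$ with $\WO(K)\subset Y(F)$. Let $\Eis_!$ and $\Eis_{!*}$ be the functors $Shv(\Bun_M)\to Shv(\Bun_G)$ of \cite{BG}. The first is the $*$-pull-back to $\Bun_P$ followed by the $!$-direct image. The second uses instead the Drinfeld compactification $\widetilde{\Bun}_P$ with its $\IC$-sheaf as the kernel.

\begin{Thm}
\label{Th_sheaves}
For $K\in Shv(\Bun_M)$ every element of $\WO(\Eis_!K)$ is conjugate to an element of $\WO(K)+\gu$. In particular, if $\OO'=\Ind_{\gm}^{\gg}(\OO)$ then $\Eis_!$ sends $\Fil_{\ov{\OO}}(M)$ to $\Fil_{\ov{\OO}'}(G)$. If $[G,G]$ is simply-connected, as in \cite{BG}, the same holds for $\Eis_{!*}$.
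\end{Thm}

\section{Examples}

In this section $F$ is a number field.

\ssec{Cusp forms}

\sssec{} If $\pi$ consists of cusp forms, then $\delta(Q,f)\notin\cS(\pi)$ for $Q\ne G$. By Theorem~\ref{Th_periods}~i), the period attached to $(N,\chi)$ vanishes on all cusp forms unless $\Lambda(N,\chi)$ contains a nilpotent element distinguished in $G$.

\ssec{Discrete spectrum of $\GL_n$}

\sssec{} Let $n=mr$, let $\tau$ be a cuspidal representation of $\GL_m(\A)$, and $\Delta(\tau,r)$ the corresponding Speh representation. By \cite{MW2}, these exhaust the discrete spectrum of $\GL_n$. Pick any $x\in\mathfrak{gl}_n(F)$ whose minimal polynomial is irreducible of degree $m$.

\begin{Pp} The period attached to a datum $(N,\chi)$ is nonzero on $\Delta(\tau,r)$ iff $\Lambda(N,\chi)$ contains a conjugate of $x$.
\end{Pp}
\begin{proof}
The data for which $\Lambda(N,\chi)$ contains a conjugate of $x$ form a spectrum $\cS_x$. Indeed, in (S2) the space $\Lambda(N,\chi'|_N)$ is the union of the spaces $\Lambda(N',\chi'+\lambda)$. By Theorem~\ref{Th_periods}~i), it suffices to compare $\cS_x$ with $\cS(\Delta(\tau,r))$ on the data $\delta(Q,f)$ with $f$ distinguished in $L$. Here $L=\prod\GL_{n_i}$ and $f$ is regular in $\gl$.

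The constant term of $\Delta(\tau,r)$ along $Q$ is nonzero iff $m$ divides all $n_i$, and then it is a twist of $\otimes_i\Delta(\tau,n_i/m)$. The latter is generic iff all $n_i=m$ (\cite{MW2}, \cite{JL}). On the other side, $\delta(Q,f)\in\cS_x$ iff $F^n$ has an $x$-stable flag whose subquotients are cyclic $F[x]$-modules of dimensions $n_i$. Since $F[x]$ is a field of degree $m$, this also happens iff all $n_i=m$.
\end{proof}

\ssec{Degenerate Eisenstein series}

\sssec{} Let $\tau$ be the trivial representation of $M(\A)$. Then all the Fourier coefficients can be listed: $\WO(\Eis_s(\tau))=G(F)\cdot\gu$. One inclusion is Theorem~\ref{Th_Eis}~i). Conversely, let $f\in\gu$ and let $h$ be adapted to $f$. The conjugates of $P$ whose nilradical contains $f$ form an $h$-stable projective variety. The limit of $P$ under $h$ is an $F$-point of it fixed by $h$. So, after a conjugation $f\in\gu$ and $h$ lies in $M$, and Proposition~\ref{Pp_criterion} applies.

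\section{Coadjoint orbits in a spectrum}

\ssec{} In this section $p$ is large, and $\cS$ is a spectrum. We check that the part of Kirillov's theory \cite{Ki} that we need follows from (S1) and (S2).

\sssec{} Let $\gn$ be a subalgebra of the nilradical of a parabolic and $\xi\in\gn^*$. A subalgebra $\ga\subset\gn$ is \emph{subordinate} to $\xi$ if $\xi([\ga,\ga])=0$. It is a \emph{polarization} if, moreover, it is a maximal isotropic subspace for the form $\xi([\cdot,\cdot])$. Say that a subordinate $\ga$ \emph{carries} $\xi$ if $(\exp\ga,\xi\circ\log)\in\cS$. Any subalgebra of $\ga$ is reached from $\ga$ by passing repeatedly to an ideal of codimension one. By (S2), it then also carries $\xi$.

Let $\cS(\gn)\subset\gn^*$ be the set of those $\xi$ which are carried by all their subordinate subalgebras. This is compatible with conjugation. For a linear datum we have $(N,\chi)\in\cS$ iff $d\chi\in\cS(\gn)$.

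\begin{Lm}
\label{Lm_polarization}
If one polarization carries $\xi$, then $\xi\in\cS(\gn)$.
\end{Lm}
\begin{proof}
Use induction on $\dim\gn$. If $\xi([\gn,\gn])=0$, the only polarization is $\gn$, and we are done. Otherwise, let $\gz\ne\gn$ be the largest ideal with $\xi([\gn,\gz])=0$. Pick $y\notin\gz$ with $[\gn,y]\subset\gz$. Then $\gz+Fy$ is an ideal, so $\gn_0=\{x\mid\xi([x,y])=0\}$ has codimension one in $\gn$. It contains $\gz+Fy$, and it contains $[\gn,\gn]$ by the Jacobi identity.

For a subordinate $\ga\supset\gz$ set $\ga_0=\ga\cap\gn_0$ and $\ga'=\ga_0+Fy$. Then $\ga'$ is a subordinate subalgebra of $\gn_0$. If $\ga\subset\gn_0$ then $\ga\subset\ga'$. Suppose there is $x\in\ga-\gn_0$. Then $y\notin\ga$, and $\ga_0$ has codimension one in both $\ga$ and $\ga'$. The element $\exp(ty)$, $t\in F$, normalizes $\ga$ and $\ga_0$, fixes $\xi|_{\ga_0}$, and changes $\xi(x)$ by $\pm t\xi([x,y])$. So, all extensions of $\xi|_{\ga_0}$ to $\ga$ are conjugate. Using $\exp(tx)$, one gets the same for $\ga'$. By (S1) and (S2), if one of $\ga,\ga_0,\ga'$ carries $\xi$, then all three do.

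A polarization $\ga$ contains $\gz$. If it carries $\xi$, then in both cases $\ga'$ is a polarization of $\xi|_{\gn_0}$ which carries $\xi$. By induction, $\xi|_{\gn_0}\in\cS(\gn_0)$. Now let $\ga$ be any subordinate subalgebra. Replacing it by $\ga+\gz$, we may assume that it contains $\gz$. Then $\ga'$ carries $\xi$, hence so does $\ga$.
\end{proof}

\begin{Pp}
\label{Pp_Kirillov}
For $\gn\subset\gn'$ the restriction maps $\cS(\gn')$ onto $\cS(\gn)$.
\end{Pp}
\begin{proof}
Only the surjectivity needs a proof. We may assume that $\gn$ is an ideal of codimension one. Let $\xi\in\cS(\gn)$. Since $[\gn',\gn']\subset\gn$, the form $\xi([\cdot,\cdot])$ is defined on $\gn'$. Pick a complete flag of ideals of $\gn'$ passing through $\gn$. Let $\ga'$ be the sum of the radicals of the restrictions of this form to the members of the flag. By \cite{Ve}, $\ga'$ is a polarization of every extension of $\xi$ to $\gn'$, and $\ga=\ga'\cap\gn$ is a polarization of $\xi$.

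If $\ga'=\ga$, it carries every extension of $\xi$. Otherwise, the extensions of $\xi$ to $\gn'$ correspond bijectively to the extensions of $\xi|_{\ga}$ to $\ga'$, and by (S2) one of them is carried by $\ga'$. Apply Lemma~\ref{Lm_polarization}.
\end{proof}

\section{Deformation of the grading}
\label{Sect_deformation}

\ssec{Pairs}

\sssec{} Fix $c\in\{0,1\}$. If $c=0$, assume $p$ large. The case $c=0$ gives Theorem~\ref{Th_periods}. The case $c=1$ is used for Eisenstein series. For representations in characteristic zero it is contained in \cite{GGS1}, \cite{GGS2}, \cite{GGKPS}. We need it for any spectrum, and one proof covers both cases.

A \emph{pair} $(S,x)$ consists of a rational cocharacter $S$ and $x\in\gg_{S\ge-2}$. Its \emph{leading term} is the nilpotent element $x_{-2}$. The pair is \emph{pure} if $x=x_{-2}$. The functional $B(x,\cdot)$ on $\gg_{S>c}$ depends only on
$$
\Lambda(S,x)=x+\gg_{S\ge-c}.
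$$
For $c=0$ say that the pair \emph{occurs} in $\cS$ if this functional lies in $\cS(\gg_{S>0})$. For $c=1$ the functional defines a homomorphism $U_{S>1}\to U_{S>1}/U_{S>2}\to\Ga$, and we say that the pair occurs if this datum lies in $\cS$. A datum occurs if it lies in $\cS$.

\sssec{} Say that a pair or a linear datum $a$ \emph{splits} into a family of pairs $b_i$ if
\begin{itemize}
\item in every spectrum, $a$ occurs iff some $b_i$ occurs;
\item $G(F)\cdot\Lambda(a)=\bigcup_iG(F)\cdot\Lambda(b_i)$.
\end{itemize}
This relation is transitive. If the family has one element, we speak of \emph{equivalent} pairs. By (S1), $(S,x)$ is equivalent to $(S,\Ad_ux)$ for $u\in U_{S>0}(F)$. Two pairs $(S,x)$ and $(S',x)$ are equivalent if $S,S'$ commute and $\gg_{S>c}=\gg_{S'>c}$.

Below $\eps$ denotes a sufficiently small positive rational number. Let $Z'$ commute with $S$, set $S'=S+\eps Z'$, and assume $x\in\gg_{S'\ge-2}$. We have $\gg_{S'>c}=\gg_{S>c}\oplus\gg_{S=c,\,Z'>0}$. By Proposition~\ref{Pp_Kirillov} for $c=0$, and by (S2) for $c=1$,
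\begin{equation}
\label{eq_split}
(S,x)\ \text{splits into the pairs}\ (S',x+w),\quad w\in\gg_{S=-c,\,Z'<0}.
\end{equation}

\sssec{}
\label{Sect_choices}
Given a pair $(S,x)$ with leading term $f$, we make the following choices. Let $\tilde A$ be a maximal split torus of the stabilizer of $Ff$ containing $S$. Let $h$ be a cocharacter of $\tilde A$ adapted to $f$. Let $A\subset\tilde A$ be the largest subtorus fixing $f$. It is a maximal split torus of $Z_G(f)$, so $f$ is distinguished in $L=Z_G(A)$. We have $S=h+Z$, where $Z$ is a rational cocharacter of $A$. Finally, let $\gs$ be an $\tilde A$-stable complement to $[f,\gg]$ in $\gg$. By Section~\ref{Sect_adapted},
$$
\gs\subset\gg_{h\ge0}.
$$
The case $f=0$, $h=0$ is allowed.

\begin{Lm}
\label{Lm_slice}
i) Any element of $f+\gg_{S>-2}$ is conjugate under $U_{S>0}(F)$ to an element of $f+\gs_{S>-2}$.

\smallskip\noindent
ii) If $0\ne v\in\gs$ and $f+v$ is nilpotent, then $f<f+v$.
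\end{Lm}
\begin{proof}
i) Use (\ref{eq_Ad}) to remove the components lying in $[f,\gg]$, in increasing order of the degree.

ii) The curve $t^2\Ad_{h(t)}(f+v)$ lies in $f+\gs$ and tends to $f$ as $t\to0$. It lies in the orbit of $f+v$, because nilpotent orbits are stable under homotheties. So, $f\le f+v$. Since $\gs$ is complementary to the tangent space of the orbit of $f$, this orbit meets $f+\gs$ in a set of which $f$ is an isolated point. So, it does not contain the curve.
\end{proof}

Call a pair \emph{reduced} if it is $(S,f+v)$ with $v\in\gs_{-2<S<-c}$. By Lemma~\ref{Lm_slice}, every pair is equivalent to a reduced one with the same leading term. For a reduced pair $v\in\gg_{Z<0}$, because $h\ge0$ and $S<0$ on the weights of $v$.

\begin{Lm}
\label{Lm_wall}
Let $f,h,A,\gs$ be as above. Let $Z,Z'$ be any rational cocharacters of $A$, and $S=h+Z$.

\smallskip\noindent
i) If $x\in f+\gg_{S>-2}$, then $(S,x)$ splits into the pairs $(S+\eps Z',x+w)$ with $w\in\gs_{S=-c,\,Z'<0}$.

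\smallskip\noindent
ii) If $x\in f+\gg_{S\ge-2,\,Z<0}$, then $(S,x)$ is equivalent to $(S-\eps Z,x)$.
\end{Lm}
\begin{proof}
In ii) set $Z'=-Z$. In both cases $x\in\gg_{S'\ge-2}$ for $S'=S+\eps Z'$, so (\ref{eq_split}) applies. Lift $y\in\gg_{S=2-c}$ to $u\in U_{S\ge2-c}(F)\subset U_{S'>0}(F)$. By (\ref{eq_Ad}),
$$
\Ad_u(x+w)\equiv x+w+[y,x_{-2}]\mod\gg_{S>-c}.
$$
So, up to equivalence $(S',x+w)$ depends only on the image of $w$ in
\begin{equation}
\label{eq_quotient}
\gg_{S=-c}\,/\,(\gg_{S=-c,\,Z'\ge0}+[\gg_{S=2-c},x_{-2}]).
\end{equation}
In i) we have $x_{-2}=f$, and $\gs_{S=-c,\,Z'<0}$ maps isomorphically onto (\ref{eq_quotient}).

In ii) the space (\ref{eq_quotient}) is spanned by the images of $\gg_{S=-c,\,Z=j}$ for $j>0$. On this subspace $h=-c-j<0$. So, any of its elements is $[y,f]$ with $y\in\gg_{S=2-c,\,Z=j}$, and it differs from $[y,x_{-2}]$ by an element of $\gg_{S=-c,\,Z<j}$. By induction on $j$, the space (\ref{eq_quotient}) is zero.
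\end{proof}

\ssec{Terminal pairs}

\sssec{} Call a pure pair $(S,f)$ \emph{terminal} if, for some choices as in Section~\ref{Sect_choices}, one has $Z_G(Z)=L$ and $\gg_{S>c}=\gg_{Z>0}\oplus\gl_{h>c}$.

\begin{Pp}
\label{Pp_terminal}
Every pair with leading term $f$ splits into terminal pairs $(S',f')$ with $f\le f'$. If the pair is reduced and not pure, one may arrange that $f<f'$ for all of them.
\end{Pp}
\begin{proof}
Use descending induction on the dimension of the orbit of $f$. We may assume that the pair is a reduced pair $(S,f+v)$. Set $S_t=h+tZ$, so $S=S_1$. Call $t$ \emph{critical} if some weight $\alpha$ of $\tilde A$ on $\gg$ with $\alpha(Z)\ne0$ satisfies $\alpha(S_t)\in\{\pm c,\pm2\}$. There are finitely many critical values.

Suppose first $v\ne0$. We describe a step which applies to any reduced pair $(S_t,f+v)$ with $t\ge1$ and $v\ne0$. As $t$ grows, the values of $S_t$ on the weights of $v$ decrease to $-\infty$. So, there is a critical value bigger than $t$. Let $t'$ be the first one. By Lemma~\ref{Lm_wall}~i), our pair splits into the pairs $(S_{t+\eps},f+v+w)$ with $w\in\gs_{S_t=-c,\,Z<0}$. Here $v+w$ is a nonzero element of $\gs_{Z<0}$, and $v+w\in\gg_{-2\le S_{t'}<-c}$ by the choice of $t'$. Each of these pairs is equivalent to $(S_{t'-\eps},f+v+w)$, hence to
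$$
(S_{t'},f+v+w)
$$
by Lemma~\ref{Lm_wall}~ii). If $v+w$ has no component in $\gg_{S_{t'}=-2}$, this pair is again reduced and not pure, and we repeat the step. Otherwise, its leading term is $f+v'$ with $0\ne v'\in\gs$. Then $f<f+v'$ by Lemma~\ref{Lm_slice}, and the induction hypothesis applies. The number of repetitions is bounded by the number of critical values.

Now suppose $v=0$. Apply Lemma~\ref{Lm_wall}~i) with $Z'$ such that $Z_G(Z')=L$. The resulting pairs with $w\ne0$ are reduced and not pure, so they have been treated. The pair with $w=0$ is pure, with $Z$ replaced by $Z+\eps Z'$. Thus, we may assume $Z_G(Z)=L$. Increase $t$ as above. At each step we split off reduced pairs which are not pure, and we keep the pure pair $(S_t,f)$. For $t$ beyond the last critical value it is terminal.
\end{proof}

\begin{Pp}
\label{Pp_pure}
Let $\cS$ be a spectrum and $(S,f)$ a pure pair.

\smallskip\noindent
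i) If $(S,f)$ is terminal, it occurs iff $\delta(P_Z,f)\in\cS$.

\smallskip\noindent
ii) If $(S,f)$ occurs then $f\in\WO(\cS)$.

\smallskip\noindent
iii) If $f$ is a maximal element of $\WO(\cS)$, then $(S,f)$ occurs.
\end{Pp}
\begin{proof}
i) For $c=1$ the datum of the pair is $\delta(P_Z,f)$. Let $c=0$. The extensions of $B(f,\cdot)$ from $\gg_{Z>0}\oplus\gl_{h\ge2}$ to $\gg_{S>0}$ are given by the elements of $f+\gl_{h=-1}$. Since $\gl_{h=-1}=[f,\gl_{h=1}]$, they are all conjugate under $(L\cap U_{h\ge1})(F)$. Apply Proposition~\ref{Pp_Kirillov}. The same argument with $G$ in place of $L$ shows that $(h,f)$ occurs iff $f\in\WO(\cS)$.

Let $S_t=h+tZ$, and subdivide $[0,1]$ by the critical values. Let $t<t'$ be consecutive points of the subdivision. By Lemma~\ref{Lm_wall}, $(S_t,f)$ splits into $(S_{t'},f)$ and a family of reduced pairs with leading term $f$ which are not pure.

ii) If $(S_{t'},f)$ occurs, then so does $(S_t,f)$. Descend from $t=1$ to $t=0$.

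iii) If a reduced pair with leading term $f$ occurs and is not pure, then by Proposition~\ref{Pp_terminal} and ii) there is $f'\in\WO(\cS)$ with $f<f'$. This is excluded. So, if $(S_t,f)$ occurs, then so does $(S_{t'},f)$. Ascend from $t=0$ to $t=1$.
\end{proof}

\sssec{End of the proof of Theorem~\ref{Th_periods}} Take $c=0$. Pick $S$ with $\gn\subset\gg_{S>0}$, and rescale it so that $\gg=\gg_{S>-2}$. By Proposition~\ref{Pp_Kirillov}, $(N,\chi)$ splits into the pairs $(S,x)$, $x\in\Lambda$. By Proposition~\ref{Pp_terminal}, it splits into terminal pairs $(S_i,f_i)$. Since $f_i\in\Lambda(S_i,f_i)\subset G(F)\cdot\Lambda$, we may conjugate each of them so that $f_i\in\Lambda$. Now i) and ii) follow from Proposition~\ref{Pp_pure}~i) and ii).

Let $\xi\in\Lambda$ be the element given in iii). It is conjugate to an element of $\Lambda(S_i,f_i)$ for some $i$. By Lemma~\ref{Lm_slice}, either $\xi$ is conjugate to $f_i$ or $f_i<\xi$. The latter contradicts the minimality of $\xi$ in $\Lambda$. So, $f_i$ is a maximal element of $\WO(\cS)$, and $(S_i,f_i)$ occurs by Proposition~\ref{Pp_pure}~iii). Hence, $(N,\chi)\in\cS$. \QED

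\sssec{Proof of Corollary~\ref{Cor_rules}} A closed invariant cone which meets $\Lambda(N_f,\chi_f)=f+\gg_{h\ge-1}$ contains $f$. Indeed, $t^2\Ad_{h(t)}$ contracts this affine space to $f$.

i) Let $f\in\WO(\pi|_{[H]})$. The datum $(N_f,\chi_f)$ of $H$, viewed as a datum of $G$, lies in $\cS(\pi)$. By Theorem~\ref{Th_periods}~ii), $\pr(\WO(\pi))$ meets $f+\gh_{h\ge-1}$. Apply the above remark to $H$.

ii) Apply i) to the diagonal $G\subset G\times G$, using $\WO(\pi\boxtimes\pi')=\WO(\pi)\times\WO(\pi')$.

iii) Let $f\in\WO(\Phi)$. Unfold the period as a sum over $H(F)\backslash G(F)/N_f(F)$. We find a conjugate $(N,\chi)$ of $(N_f,\chi_f)$ such that the period of an element of $\rho^*\tau$ over $[N\cap H]$ against $\chi$ is nonzero. Then $\chi|_{N\cap H}$ descends to $\rho(N\cap H)$ and gives a datum in $\cS(\tau)$. By Theorem~\ref{Th_periods}~ii), there is $y\in\WO(\tau)$ such that $\rho^*y$ and $d\chi$ agree on $\gn\cap\gh$. So, they have a common extension $x\in\gg^*$. Then $x\in\Lambda(N,\chi)$, and the above remark applies. \QED

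\section{Eisenstein series}

\ssec{} In this section we prove Theorem~\ref{Th_Eis}. From now on $c=1$.

\sssec{} Say that a nilpotent $f\in\gg$ with an adapted cocharacter $h$ is \emph{in position} if $h$ lies in $M$. Let then $f_M$ be the component of $f$ in $\gm$, so $(h,f_M)$ is a pure pair for $M$. Looking at the root subgroups, we see that
$$
N_f\cap P=(N_f\cap M)\ltimes(N_f\cap U),
$$
and that these groups are split. The datum $(N_f\cap M,\chi_f)$ of $M$ is the one attached to $(h,f_M)$. Since $f$ is homogeneous, $\chi_f$ is trivial on $N_f\cap U$ iff $B(f,\gu)=0$, that is, iff $f\in f_M+\gu$.

\begin{Lm}
\label{Lm_position}
Any conjugate of $(N_f,\chi_f)$ is conjugate under $P(F)$ to a datum $(N_{f'},\chi_{f'})$, where $(f',h')$ is a conjugate of $(f,h)$ in position.
\end{Lm}
\begin{proof}
It suffices to treat $(N_f,\chi_f)$ itself. By (\cite{BT}, Section~4), $P\cap P_h$ contains a maximal split torus $A_0$ of $G$. Conjugating by $P(F)$, we may assume $A_0\subset M$. The maximal split tori of $P_h$ are conjugate under $P_h(F)=U_{h>0}(F)Z_G(h)(F)$. So, there is $u\in U_{h>0}(F)$ such that $h'=uhu^{-1}$ lies in $A_0$. Set $f'=\Ad_uf$. The element $u$ normalizes $N_f$ and acts trivially on $U_{h\ge2}/U_{h>2}$. So, $(N_{f'},\chi_{f'})=(N_f,\chi_f)$.
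\end{proof}

\begin{Pp}
\label{Pp_criterion}
A nilpotent element lies in $\WO(\Eis_s(\tau))$ iff it has a conjugate $f$, with an adapted $h$, such that $(f,h)$ is in position, $f\in f_M+\gu$, and $(h,f_M)$ occurs in $\cS(\tau)$.
\end{Pp}
\begin{proof}
Write $(N,\chi)=(N_f,\chi_f)$ and $N_{\gamma}=N\cap\gamma^{-1}P\gamma$. The period of $E(\phi,s)$ at $g$ is the absolutely convergent sum
\begin{equation}
\label{eq_unfold}
\sum_{\gamma\in P(F)\backslash G(F)/N(F)}\ \int_{N_{\gamma}(F)\backslash N(\A)}\phi_s(\gamma ng)\,\psi(-\chi(n))\,dn.
\end{equation}
Suppose that the term of $\gamma$ is nonzero. By Lemma~\ref{Lm_position}, after a conjugation we may assume that $\gamma=1$ and $(f,h)$ is in position. The inner integral over $[N\cap P]$ of some right translate of $\phi_s$ is nonzero. So, $\chi$ is trivial on $N\cap U$, and the period of an element of $\tau$ over $[N\cap M]$ is nonzero. This is the stated condition.

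Conversely, let $(f,h)$ satisfy the condition. The restriction $I(\tau)\to\tau$ is surjective. So, there are $\phi$ and $g\in M(\A)$ such that the continuous function
$$
W(n)=\int_{[N\cap P]}\phi_s(n'ng)\,\psi(-\chi(n'n))\,dn'
$$
on $(N\cap P)(\A)\backslash N(\A)$ is nonzero at $n=1$. We must rule out a cancellation in (\ref{eq_unfold}).

Let $\mu_{\gamma}$ be the direct image of the measure $\phi_s(\gamma ng)\psi(-\chi(n))dn$ under the map $n\mapsto P(\A)\gamma ng$ to the compact space $P(\A)\backslash G(\A)$. By the absolute convergence, $\mu=\sum\mu_{\gamma}$ is a finite complex measure. The measure $\mu_1$ is the direct image of $W(n)dn$ under a continuous injective map, so $\mu_1\ne0$. The measure $\mu_{\gamma}$ is concentrated on the $\sigma$-compact set $P(\A)\gamma N(\A)g$. If this set meets $P(\A)N(\A)g$, then $\gamma$ is an $F$-point of $PN$. Since $N\cap P$ is split unipotent, this implies $\gamma\in P(F)N(F)$. So, the restriction of $\mu$ to $P(\A)N(\A)g$ is $\mu_1$, and $\mu\ne0$.

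The $\mathbf K$-finite functions are dense in the space of continuous functions on $P(\A)\backslash G(\A)$. Pick such a function $a$ with $\int a\,d\mu\ne0$. Then $a\phi\in I(\tau)$, and the period of $E(a\phi,s)$ at $g$ is $\int a\,d\mu$.
\end{proof}

\sssec{End of the proof of Theorem~\ref{Th_Eis}} Part i) follows from Proposition~\ref{Pp_criterion} and Proposition~\ref{Pp_pure}~ii) applied to $M$.

ii) The induced orbit meets $\OO+\gu$ in a dense open $M$-stable subset. So, it meets the affine space $y+\gu$ in a nonempty open subset, which has $F$-points. Let $f$ be such a point and $h$ adapted to $f$. The equivariant surjection
$$
G\times^P(\ov{\OO}+\gu)\to\ov{\Ind_{\gm}^{\gg}(\OO)}
$$
is a map of irreducible varieties of the same dimension, so its fibre over $f$ is finite. View this fibre as a subset of $G/P$. It is stable under $h$, because $h$ rescales $f$ and $\ov{\OO}+\gu$ is a cone. So, $h$ fixes each of its points, and in particular $h$ lies in $P$. Conjugating by $U(F)$, which preserves $y+\gu$, we may assume that $h$ lies in $M$. Then $(f,h)$ is in position and $f_M=y$. By Proposition~\ref{Pp_pure}~iii), $(h,y)$ occurs in $\cS(\tau)$. Apply Proposition~\ref{Pp_criterion}. \QED

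\section{Case of sheaves}

\ssec{The spectrum of a sheaf}
\label{Sect_sheaf_periods}

\sssec{} Keep the setting 3) of Section~\ref{Sect_sources}, and extend the scalars to $k'$. Each sheaf below is obtained from a sheaf over $k$ by operations defined over a finitely generated extension $k_0$ of $k$. Any point of a $k_0$-variety is the image of a $k'$-point. So, isomorphisms can be checked on $*$-fibres at $k'$-points.

Let $Y$ be a stack with a function $\ev:Y\to\A^1$ and a sheaf $\cL$. Call $Y$ \emph{negligible} if $\ev_!\cL$ is constant, that is, a pull-back from the point. The constant objects of $Shv(\A^1)$ are stable under cones and colimits. So, a disjoint union of negligible stacks, or a stack with a finite stratification by negligible ones, is negligible. We use two more rules.
\begin{itemize}
\item[(a)] If all the fibres of $Y\to T$ over $k'$-points are negligible, then the $!$-direct image $\cM$ of $\cL$ to $T\times\A^1$ is a pull-back from $T$. In particular, $Y$ is negligible.
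\item[(b)] If $Y'\to Y$ is a locally trivial fibration in affine spaces, then $Y'$ is negligible iff $Y$ is.
\end{itemize}
For (a), check on fibres that $\cM\to\pr^!\pr_!\cM$ is an isomorphism, where $\pr:T\times\A^1\to T$ is the projection. The rule (b) follows from the projection formula.

\sssec{} Trivialize the canonical bundle $\Omega$ at the generic point of $X$. Let $\A$ be the ring of ad\`eles of $F$ and $\hat\cO\subset\A$ the integral ad\`eles. An element $g\in G(\A)$ defines a generically trivialized $G$-torsor $\cF_g$. A \emph{model} of a datum $(N,\chi)$ at $g$ is a group scheme $\cN$ on $X$ with generic fibre $N$, which is a successive extension of vector bundles, and such that $N\to G$ and $\chi$ extend to homomorphisms $\cN\to\on{Aut}(\cF_g)$ and $\cN\to\Omega$.

Arbitrarily small models exist. Indeed, a central series of $N$ with quotients $\Ga$ gives coordinates in which the $i$-th coordinate of a product $ab$ is $a_i+b_i$ plus a polynomial without constant term in the $a_j,b_j$ for $j<i$. Let the $i$-th coordinate run through $\cO(-D_i)$, where $D_1\gg D_2\gg\ldots\gg0$. The same construction gives compatible models for the terms of an exact sequence.

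For a model $\cN$ the stack $\Bun_{\cN}$ is of finite type, and we have maps $\Bun_{\cN}\to\Bun_G$ and $\ev:\Bun_{\cN}\to\on{H}^1(X,\Omega)=\A^1$. Equip it with the $*$-pull-back of $K$. If $\cN_1\to\cN_2$ are two models, then $\Bun_{\cN_1}\to\Bun_{\cN_2}$ is a locally trivial fibration whose fibre is the affine space $\cN_2(\hat\cO)/\cN_1(\hat\cO)$. By (b), the negligibility does not depend on the model.

\begin{Def} Let $\cS(K)$ be the set of data $(N,\chi)$ such that for some $g\in G(\A)$ and a model $\cN$ at $g$ the stack $\Bun_{\cN}$ is not negligible.
\end{Def}

\begin{Lm} $\cS(K)$ is a spectrum.
\end{Lm}
\begin{proof}
For (S1) translate $g$ by $G(F)$. For (S2) pick compatible models $1\to\cN\to\cN'\to\cV\to1$ at $g$ with $\on{H}^0(X,\cV)=0$. Set $E=\on{H}^1(X,\cV)$. Then $E^*=\on{Hom}(\cV,\Omega)\subset V^*$, and any given $\lambda\in V^*$ lies in $E^*$ if the models are small. Let $\cM$ be the direct image of our sheaf under $\Bun_{\cN'}\to E\times\A^1$, where the second component is given by $\chi'$.

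The fibre of $\Bun_{\cN'}\to E$ over the class of $n'\in N'(\A)$ is the stack of torsors for a model of $(N,\chi'|_N)$ at $n'g$, with $\ev$ shifted by a constant. The direct image of $\cM$ under $(e,a)\mapsto a+\lambda(e)$ is the complex on $\A^1$ attached to $(N',\chi'+\lambda)$ at $g$. These complexes are the restrictions to $\{\lambda\}\times\A^1$ of the Radon transform $R\cM\in Shv(E^*\times\A^1)$. By (a), it suffices to show that $\cM$ is a pull-back from $E$ iff $R\cM$ is a pull-back from $E^*$.

The functor $R$ sends pull-backs to pull-backs, and so does the transposed functor $R'$. The kernel of $R'R$ at $(e,a,e',a')$ is the compactly supported cohomology of $\{\lambda\mid a'-a=\lambda(e-e')\}$. Over $e=e'$ it is a shift of the constant sheaf on the diagonal. Over $e\ne e'$ it is a constant complex. So, there is a map $R'R\cM\to\cM[-2\dim E]$ whose cone is a pull-back from $E$. Our claim follows.
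\end{proof}

\begin{Lm}
\label{Lm_compare}
The sheaf $K$ has no Fourier coefficients corresponding to an orbit $\OO$ in the sense of (\cite{Ly}, Definition~2.1.8) iff $\WO(K)\cap\OO(F)=\emptyset$.
\end{Lm}
\begin{proof}
Let $h$ be adapted to a $k$-point of $\OO$. Set $Q=P_h$ and $N=U_{h\ge2}$. Since $G$ is split, every $f\in\OO(F)$ is conjugate to an $F$-point of the open $Z_G(h)$-orbit in $\gg_{h=-2}$, and $h$ is adapted to all such points. By the Iwasawa decomposition, it suffices to consider $g\in Q(\A)$. Then $\cF_g$ comes from a $Q$-torsor $\cF$, and every $Q$-torsor arises in this way. Let $N_{\cF}$ be the twist of $N$ by $\cF$.

If $\chi_f:N_{\cF}\to\Omega$ has a pole, take a model $\cN\to N_{\cF}$. On each fibre of $\Bun_{\cN}\to\Bun_{N_{\cF}}$ the sheaf is constant. The function $\ev$ on it is, up to a constant, the sum of the residues of $\chi_f$, so it is a trivial fibration over $\A^1$. By (a), $\Bun_{\cN}$ is negligible.

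Otherwise, $N_{\cF}$ is a model, and $(\cF,\chi_f)$ gives a point of the stack $\cY^0_P$ or $\cY^0_M$ of \cite{Ly}. All $k'$-points of that stack are obtained in this way. Let $p>0$ and $a\in k'^*$. By base change, the fibre at $(\cF,a\chi_f)$ of the Fourier transform of \emph{loc.cit.} is, up to a shift, the fibre at $a$ of the Fourier transform of $\ev_!(K|_{\Bun_{N_{\cF}}})$. These fibres vanish for all $a\ne0$ iff the latter complex is constant. For $p=0$ this constancy is what the vanishing means in the Kirillov model.
\end{proof}

\sssec{} Let $\cH$ be a stack classifying a point of a scheme $T$ of finite type parametrizing divisors $D$ on $X$, two $G$-torsors, and an isomorphism between them over $X-D$ with poles of bounded order. Let $h^{\leftarrow},h^{\to}:\cH\to\Bun_G$ be the projections. Let $\cA\in Shv(\cH)$ be a pull-back from the local Hecke stack over $T$. The following extends (\cite{Ly}, Theorem~2.1.11).

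\begin{Lm}
\label{Lm_Hecke}
One has $\cS(h^{\leftarrow}_!((h^{\to})^*K\otimes\cA))\subset\cS(K)$.
\end{Lm}
\begin{proof}
Let $(N,\chi)\notin\cS(K)$, and let $\cN$ be a model at $g$. We must show that $\Bun_{\cN}\times_{\Bun_G}\cH$ is negligible. By (a), we may fix $D$. By (b), we may then shrink $\cN$ so that $\cN\to\on{Aut}(\cF_g)$ is trivial to a high order along $D$. Our stack becomes $\Bun_{\cN}\times Z$, where $Z$ is a subscheme of finite type of the affine grassmannian at $D$, and $\cA$ comes from $Z$. For $z\in Z(k')$ the group scheme $\cN$ is a model at $gz$. So, all the fibres over $Z$ are negligible.
\end{proof}

\ssec{Proof of Theorem~\ref{Th_sheaves}}

\sssec{} Let $f\in\gg$ be a nilpotent element which is not conjugate to an element of $\WO(K)+\gu$. As in Lemma~\ref{Lm_compare}, we may assume that $h$ is defined over $k$, and that it lies in a maximal torus of $M$. Set $Q=P_h$ and $N=N_f$. Fix a $Q$-torsor $\cF$ such that $\chi_f$ is regular on $N_{\cF}$. By base change, we must show that
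$$
Y=\Bun_{N_{\cF}}\times_{\Bun_G}\Bun_P,
$$
equipped with the pull-back of $K$ from $\Bun_M$, is negligible. We may fix a connected component of $\Bun_M$, so that $Y$ is of finite type. The sum (\ref{eq_unfold}) will be replaced by a stratification, and its inner integrals by a groupoid of modifications at a point, in the manner of (\cite{Ly}, Section~4.2).

\sssec{} A point of $Y$ gives a $G$-torsor with reductions to $Q$ and to $P$, hence a map $X\to Q\backslash G/P$. For $w$ in the Weyl group and $z\in X$ let $Y_{w,z}\subset Y$ be the reduced locally closed substack where both $z$ and the generic point of $X$ go to the double coset of $w$. Set
$$
R=Q\cap wPw^{-1},\qquad N_w=N\cap R.
$$
Since $X\times Y_{w,z}$ is reduced, it maps to the reduced closure of this double coset. So, the two reductions come from an $R$-torsor on a neighbourhood of $\{z\}\times Y_{w,z}$.

Let $\cO_z$ be the completed local ring at $z$ and $t$ a uniformizer. For $r\ge0$ set $N_{w,r}=h(t)^{-r}N_w(\cO_z)h(t)^r$. This group contains $N_w(\cO_z)$ and is normalized by $R(\cO_z)$. Let $\cG_r$ be the stack classifying two points of $Y_{w,z}$ and an isomorphism between them over $X-z$, which in trivializations of the $R$-torsors at $z$ is given by an element of $N_{w,r}R(\cO_z)$. Both projections $p_1,p_2:\cG_r\to Y_{w,z}$ are locally trivial fibrations whose fibre is the affine space $N_{w,r}/N_w(\cO_z)$.

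For each $w$ finitely many $Y_{w,z_i}$ cover the locus where the generic position is $w$. The difference $Y_{w,z_i}-\bigcup_{j<i}Y_{w,z_j}$ is stable under the groupoid attached to $z_i$, and these differences stratify $Y$. Equip $\cG_r$ with the sheaf and the function pulled back by $p_2$. By (b) applied to $p_2$ and (a) applied to $p_1$, it remains to prove the following.

\begin{Lm} For $r$ large enough all the fibres of $p_1$ are negligible.
\end{Lm}
\begin{proof}
Let $y\in Y_{w,z}(k')$. Its $R$-torsor is defined on an open subset $X_y\ni z$. Extend it to an $R$-torsor $\cR$ on $X$, and set $\cN_y=(N_w)_{\cR}$. Modifying $\cR$ at the points of $X-X_y$ by a large multiple of $h$, we make $\cN_y$ so small that it acts by automorphisms of $y$ over the whole of $X$. Twisting $y$ then gives a map $\Bun_{\cN_y}\to Y$. The weights $j\ge2$ of $h$ filter $\cN_y$, and the quotients are vector bundles $\cV_j$.

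The choice of $\cR$ can be made in the same way at a geometric generic point of any irreducible substack, and it spreads out. By noetherian induction, we may choose all the $\cR$ in a bounded family. So, there is $r$ such that $\on{H}^1(X,\cV_j(jrz))=0$ for all $y$ and $j$.

Let $\cN_{y,r}$ be obtained from $\cN_y$ by replacing $N_w(\cO_z)$ with $N_{w,r}$. It is a successive extension of the bundles $\cV_j(jrz)$. So, $\Bun_{\cN_{y,r}}$ is the classifying stack of a connected unipotent group. Now $p_1^{-1}(y)$ is the fibre of $\Bun_{\cN_y}\to\Bun_{\cN_{y,r}}$ over the trivial torsor, and $p_2$ restricted to it factors through $\Bun_{\cN_y}$. By (b), it suffices to show that $\Bun_{\cN_y}$ is negligible.

Trivialize the $P$-torsor of $y$ generically. This identifies the generic fibre of $\cN_y$ with the intersection of $P$ and a conjugate of $N_f$. By Lemma~\ref{Lm_position}, for a suitable trivialization it is $N_{f'}\cap P$, where $(f',h')$ is a conjugate of $(f,h)$ in position. Up to a constant, $\ev$ is given by $\chi_{f'}$. By (b), we may replace $\cN_y$ by a smaller model which is an extension of a model $\cN_M$ of $N_{f'}\cap M$ by a model of $N_{f'}\cap U$. Our sheaf is then a pull-back from $\Bun_{\cN_M}$.

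If $f'\notin f'_M+\gu$, then $\chi_{f'}$ is a nonzero linear form on the quotient $\gu_{h'=2}$ of $N_{f'}\cap U$. A nonzero map from a vector bundle to $\Omega$ is surjective on $\on{H}^1$. So, the fibres over $\Bun_{\cN_M}$ are negligible, and we conclude by (a).

If $f'\in f'_M+\gu$, then $\ev$ also comes from $\Bun_{\cN_M}$. The map to $\Bun_{\cN_M}$ is smooth with cohomologically trivial fibres. So, up to a shift, we get the complex attached to $K$ and the pair $(h',f'_M)$. Were it not constant, Proposition~\ref{Pp_pure}~ii) would give $f'_M\in\WO(K)$, contrary to our choice of $f$.
\end{proof}

This proves Theorem~\ref{Th_sheaves} for $\Eis_!$.

\sssec{End of the proof of Theorem~\ref{Th_sheaves}} The stack $\widetilde{\Bun}_P$ has a stratification whose strata are of the form $\Bun_P\times_{\Bun_M}\cH$, where $\cH$ is a bounded Hecke stack for $M$ over a scheme of divisors. The map to $\Bun_G$ is given by the first factor, and the map to $\Bun_M$ by the other projection of $\cH$. By (\cite{BFGM}, Theorem~1.12), the $*$-restriction of $\IC_{\widetilde{\Bun}_P}$ to a stratum is the pull-back of a complex $\cA$ on the local Hecke stack. So, the contribution of this stratum to $\Eis_{!*}K$ is $\Eis_!K'$, where $K'=h^{\leftarrow}_!((h^{\to})^*K\otimes\cA)$. By Lemma~\ref{Lm_Hecke}, $\WO(K')\subset\WO(K)$.

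Each connected component of $\widetilde{\Bun}_P$ is proper over $\Bun_G$, so only finitely many of its strata meet the preimage of a given substack of finite type. Thus, the claim for $\Eis_{!*}$ follows from the one for $\Eis_!$. \QED

\end{document}
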